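# Finitely generated $q$-Araki–Woods factors need not be free

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\neq0$ and all sufficiently large finite $d$, the $q$-Gaussian factor $\Gamma_q(\mathbb R^d)$ is not isomorphic to a free group factor. More generally, fix $q\ne0$ and one of the types $\mathrm{II}_1$, $\mathrm{III}_\lambda$ ($0<\lambda\le1$). Then the $q$-Araki–Woods factors of finite-dimensional representations include infinitely many pairwise non-isomorphic factors of that type which are not free Araki–Woods factors. We also complete the proof of a conjecture of Kumar, Skalski and Wasilewski.

## 1. Introduction

Let $-1<q<1$, and let $U_t=A^{\mathrm it}$ be a strongly continuous orthogonal representation of $\mathbb R$ on a real Hilbert space $H_{\mathbb R}$. Throughout, such spaces are separable and have dimension at least $2$. Let $\Gamma_q(H_{\mathbb R},U)$ be Hiai's $q$-Araki–Woods algebra [Hi].

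For trivial $U$ this is the $q$-Gaussian algebra $\Gamma_q(H_{\mathbb R})$ of [BKS], and $\|A\|=1$. For $q=0$ it is a free Araki–Woods factor [Sh]. We count the free group factors $L(\mathbb F_n)$, $2\le n\le\infty$, among the free Araki–Woods factors.

### Previous results

The main theorem of Kumar, Skalski and Wasilewski [KSW] states that $\Gamma_q(H_{\mathbb R},U)$ is a non-injective factor and determines its type. It also states that the factor is solid and full when $\dim H_{\mathbb R}<\infty$.

Kumar and Wang [KW] proved fullness in general. Ding and Tan [DT] proved strong solidity for almost periodic $U$. Isono [Is] proved stable strong solidity for all $U$, computed the $\tau$-invariant, and distinguished a continuum of examples that are not almost periodic.

All these properties also hold for $q=0$. On whether the factors actually differ from the free ones, the following was known.

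* If $\dim H_{\mathbb R}<\infty$ and $|q|$ is small enough, depending on the representation, then $\Gamma_q(H_{\mathbb R},U)\cong\Gamma_0(H_{\mathbb R},U)$ (Guionnet–Shlyakhtenko [GS], Nelson [Ne]).
* For $q\ne0$, $\Gamma_q(\ell^2)$ is not a free group factor (Caspers [Ca]), nor is it isomorphic to any $\Gamma_{q'}(\mathbb R^d)$ [KSW, Corollary 2.10]. The factors $\Gamma_q(\ell^2)$ are pairwise non-isomorphic (Ding–Yang [DY]).
* For $q\ne0$, $\Gamma_q(H_{\mathbb R},U)$ is not biexact, and hence not free, if $U$ has a nonzero weakly mixing part or an infinite-dimensional almost periodic part with bounded spectrum [DT].

These non-isomorphism results all require an infinite-dimensional space. The finite-dimensional problem beyond small $|q|$ is recorded as open in [DY].

### New results

Two factors are *stably isomorphic* if they become isomorphic after tensoring with $B(\ell^2)$.

**Theorem A.** *For every $q_0\in(0,1)$ there is a constant $c=c(q_0)$ with the following property. Let $0<|q|\le q_0$, let $d=\dim H_{\mathbb R}<\infty$, and let $M=\Gamma_q(H_{\mathbb R},U)$.*

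1. *If $d>(\|A\|/|q|)^c$, then $M$ is not stably isomorphic to any free Araki–Woods factor.*
2. *If $M$ is stably isomorphic to $\Gamma_{q'}(K_{\mathbb R},V)$, where $0<|q'|<1$ and $d'=\dim K_{\mathbb R}<\infty$, then*
$$d\le(\|A\|/|q|)^c\,(d')^{\,c\log|q|/\log|q'|}.$$

In particular, the type computed in [KSW] is far from a complete invariant, even in finite dimensions and with $q$ fixed.

**Corollary B.**

1. *If $0<|q|\le q_0$ and $|q|^{-c}<d<\infty$, then $\Gamma_q(\mathbb R^d)$ is not an interpolated free group factor. Moreover, the C\*-algebra generated by $d$ $q$-Gaussians is not isomorphic to the one generated by $d$ free semicirculars.*
2. *Fix $q\neq0$ and any finite-dimensional $(H_{\mathbb R},U)$. The factors $\Gamma_q(H_{\mathbb R}^{\oplus n},U^{\oplus n})$, $n\geq1$, all have the same type and the same $\mathrm{Sd}$-invariant. Only finitely many are free Araki–Woods factors, and each is isomorphic to only finitely many of the others.*
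3. *The number of isomorphism classes in $\{\Gamma_q(\mathbb R^d):-1<q<1\}$ tends to infinity with $d$.*

Part 2 contrasts with the case $q=0$, where the free group factors have recently been announced to be all isomorphic [OAI]. We do not use that result.

**Theorem C.** *Let $q\ne0$, let $\dim H_{\mathbb R}=\infty$, and let $U$ be arbitrary. Then $\Gamma_q(H_{\mathbb R},U)$ is not isomorphic to a free Araki–Woods factor, nor to any $\Gamma_{q'}(K_{\mathbb R},V)$ with $\dim K_{\mathbb R}<\infty$.*

This proves [KSW, Conjecture 2.11]. Our argument covers all almost periodic $U$, including those left open in [DT]. For the other $U$ we quote [DT].

The constant $c$ is not optimized, and the threshold in Theorem A depends on $\|A\|$. We do not decide, for example, whether $\Gamma_q(\mathbb R^2)$ is a free group factor for every $q$.

### Method

The centralizer of the vacuum state contains a tuple $x$ for which the matrix $[x_jx_i-q^4x_ix_j]_{i,j}$ has norm $O(d^{-1/2})$. The main new step, Proposition 3.1, shows that this approximate relation is locally rigid modulo unitary conjugation. The resulting estimate reduces the error at each step of Popa's doubling argument for malleable deformations [Po1, Po2]. That argument can therefore be iterated arbitrarily often, although the relation is only approximate.

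The use of Schatten classes in Section 4 comes from Avsec [Av]. The averaging in Lemma 5.1(c) adapts a device from [BKS, BCKW, DY]. For related uses of malleability with approximate embeddings, see Peterson [Pe].

## 2. Background

Inner products are linear on the right. Let $H$ be the one-particle space, that is, the complexification of $H_{\mathbb R}$ completed in the deformed inner product.

On the $q$-Fock space $\mathcal F_q(H)$, with vacuum $\Omega$, let $\ell(\xi)$ and $r(\xi)$ be the left and right creation operators. Let $\Theta$ be the operator equal to $q^n$ on tensors of length $n$, with $0^0=1$. Left and right creation operators commute, and
$$
\begin{gathered}
\ell(f)^*\ell(g)=q\,\ell(g)\ell(f)^*+\langle f,g\rangle,\\
\ell(f)^*r(g)=r(g)\ell(f)^*+\langle f,g\rangle\Theta,\qquad
\ell(f)^*\Theta=q\,\Theta\,\ell(f)^*.
\end{gathered}\tag{2.1}
$$
For an orthonormal family $(f_i)$,
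$$\Big\|\sum_i\ell(f_i)\ell(f_i)^*\Big\|\le(1-|q|)^{-1}.\tag{2.2}$$

Let $S$ be the conjugation of $H_{\mathbb R}+\mathrm iH_{\mathbb R}$. In finite dimensions its norm on $H$ is $\|A\|^{1/2}$. The factor $M=\Gamma_q(H_{\mathbb R},U)$ is generated by the operators $\ell(\xi)+\ell(S\xi)^*$. The element $W(\xi)\in M$ with $W(\xi)\Omega=\xi$ is given by the Wick formula
$$W(\xi_1\otimes\dots\otimes\xi_n)=\sum_{I\subset\{1,\dots,n\}}q^{\iota(I)}\prod_{i\in I}\ell(\xi_i)\prod_{j\notin I}\ell(S\xi_j)^*,\tag{2.3}$$
where the products are in increasing order and the $\iota(I)$ are nonnegative integers.

The modular group of the vacuum state $\varphi$ is the second quantization of $U_{-t}$. The modular conjugation $J$ preserves $H$, and $J\ell(\xi)J=r(J\xi)$. See [BS, BKS, Hi] for these facts. If $\zeta$ lies in the centralizer $M_\varphi$, then $J\zeta J\,y\Omega=y\zeta^*\Omega$ for all $y\in M$.

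We quote four further results.

**(F1)** $M$ is a factor, of type $\mathrm{II}_1$ if $U$ is trivial and of type III otherwise. It is full if $\dim H_{\mathbb R}<\infty$. If $U$ is almost periodic, then $\varphi$ is almost periodic and $M_\varphi$ is a non-injective $\mathrm{II}_1$ factor [KSW, Theorems 2.4 and 2.7 and their proofs].

**(F2)** Let two faithful normal almost periodic states on a full type III factor with separable predual have factorial centralizers. Then these centralizers are stably isomorphic. The point spectrum of either modular operator is the $\mathrm{Sd}$-invariant [Co1, Theorem 4.7 and Lemma 4.8].

**(F3)** Suppose the centralizer of a faithful normal state on a free Araki–Woods factor is a non-injective factor. Then it is stably isomorphic to a free group factor. Indeed, by [HSV, Theorem 5.1] it has a nonzero corner isomorphic to a corner of the centralizer of the vacuum state. The latter centralizer is that of the almost periodic part [KSW, Theorem 2.3], so it is abelian or a free group factor [Sh].

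**(F4)** Free Araki–Woods factors, and $q$-Araki–Woods factors of finite-dimensional representations, are biexact. If $q\ne0$ and $U$ is not almost periodic, then $\Gamma_q(H_{\mathbb R},U)$ is not biexact [DT, Lemma 2.1 and Section 5].

Facts (F2) and (F3) are needed only in type III, and (F4) only for Theorem C.

## 3. Local rigidity of an approximate relation

Let $(\mathcal M,\tau)$ be a von Neumann algebra with a faithful normal tracial state. For a tuple $y=(y_1,\dots,y_m)$ put $\|y\|_2^2=\sum_i\|y_i\|_2^2$. Linear maps, and multiplication by elements of $\mathcal M$, act on tuples entrywise. For a tuple $x$ of self-adjoint elements, define a self-adjoint operator on $L^2(\mathcal M)$ by
$$\Phi_x(\zeta)=\sum_jx_j\zeta x_j.$$

A tuple $x$ of self-adjoint elements is a **$(Q,\delta)$-tuple** if
$$\Big\|\sum_ix_i^2-1\Big\|\le\delta\qquad\text{and}\qquad\big\|[x_jx_i-Qx_ix_j]_{i,j}\big\|_{M_m(\mathcal M)}\le\delta.\tag{3.1}$$
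Here $i$ is the row index.

**Proposition 3.1.** *There is an absolute constant $C_1\ge1$ with the following property. Let $0<Q\le1$, $0<\sigma\le1/10$ and $0<\varepsilon\le1$. Let $x,x'\in\mathcal M^m$ be $(Q,\sigma\varepsilon)$-tuples such that*
$$\|pxp\|_2\le\sigma\varepsilon,\quad\|px'p\|_2\le\sigma\varepsilon\qquad\text{for all projections }p\text{ with }\tau(p)\le\varepsilon^2/\sigma^2.\tag{3.2}$$
*If $\|x-x'\|_2<\varepsilon$, then there is a unitary $u\in\mathcal M$ such that*
$$\|(Q-\Phi_x)(ux'u^*)\|_2\le C_1\sigma\varepsilon.$$

*Proof.* Put $\eta=\sigma\varepsilon\le1/10$. In this proof, $O(\eta)$ denotes a number, element or tuple whose absolute value or $2$-norm is at most an absolute constant times $\eta$.

For a unitary $u$ let $F(u)=\sum_i\tau(x_iux_i'u^*)$, so that
$$\|x-ux'u^*\|_2^2=\|x\|_2^2+\|x'\|_2^2-2F(u).$$
Conditions (3.1) and (3.2) are invariant under unitary conjugation. Replacing $x'$ by a conjugate, we may therefore assume both that $\|x-x'\|_2<\varepsilon$ and that $F(u)\le F(1)+\eta^2$ for all unitaries $u$. Put
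$$Y=x-x',\qquad h=\tfrac12\sum_iY_i^2,\qquad a=\sum_ix_ix_i',\qquad k=\operatorname{Im}a.$$
Then
$$\|a\|\le2,\qquad0\le h\le4,\qquad\tau(h)\le\varepsilon^2/2,\qquad\|1-\operatorname{Re}a-h\|\le\eta.$$
Define spectral projections
$$p=1_{(\sigma^2,\infty)}(h),\qquad p_1=1_{(3/2,\infty)}(h),\qquad p_2=p-p_1.$$
Since $\tau(p)\le\varepsilon^2/\sigma^2$, condition (3.2) applies to $p$ and to $p_1$. In particular, $\|pYp\|_2\le2\eta$.

**Step 1: consequences of near-maximality.** If $1+v$ is unitary, then
$$2\operatorname{Re}\tau(av^*)+\sum_i\tau(x_ivx_i'v^*)=F(1+v)-F(1)\le\eta^2.\tag{3.3}$$
The sum over $i$ has absolute value at most $2\|v\|_2^2$.

Take $v=\exp(\mathrm ik/4)-1$. Then $\|v\|_2\le\|k\|_2/4$ and $\|v-\mathrm ik/4\|_1\le\|k\|_2^2/32$. The left side of (3.3) is therefore at least $(\frac12-\frac18-\frac18)\|k\|_2^2$. Hence $\|k\|_2\le2\eta$, and so $1-a=h+O(\eta)$. It follows that
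$$\sum_jx_jY_j=h+O(\eta),\qquad\sum_jY_jx_j'=-h+O(\eta).\tag{3.4}$$

Next take $v=-2p_1$. The left side of (3.3) is at least
$$4(\tfrac12-\eta)\tau(p_1)-4\|p_1xp_1\|_2\|p_1x'p_1\|_2.$$
By (3.2) this gives
$$\tau(p_1)\le4\eta^2.\tag{3.5}$$

**Step 2: subtracting the two relations.** By (3.1), every tuple $\zeta$ satisfies
$$\Big\|\Big(\sum_jx_jx_i\zeta_j-Qx_i\sum_jx_j\zeta_j\Big)_i\Big\|_2\le\eta\|\zeta\|_2,$$
and the same holds with $x'$ in place of $x$. Taking $\zeta=x$ and $\zeta=x'$ respectively gives
$$\Phi_x(x)=Qx+O(\eta),\qquad\Phi_{x'}(x')=Qx'+O(\eta).\tag{3.6}$$
Now take $\zeta=Y$ in both inequalities, take adjoints in the one for $x'$, and use (3.4). This gives
$$\Big(\sum_jx_jx_iY_j\Big)_i=Qxh+O(\eta),\qquad\Big(\sum_jY_jx_i'x_j'\Big)_i=-Qhx'+O(\eta).$$
Sum the identity
$$x_jx_ix_j-x_j'x_i'x_j'=x_jx_iY_j+x_jY_ix_j-x_jY_iY_j+Y_jx_i'x_j'$$
over $j$. Writing $R_i=\sum_jx_jY_iY_j$, we obtain
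$$(Q-\Phi_x)Y=Q(xh-hx')-R+O(\eta).\tag{3.7}$$

**Step 3: $R=O(\eta)$.** Let $\zeta\in\mathcal M^m$. Decompose $Y_j=p^\perp Y_j+pY_jp^\perp+pY_jp$. Then $\sum_i\tau(\zeta_iR_i)$ equals
$$\sum_{i,j}\tau\big((\zeta_ix_j)(Y_ip^\perp Y_j)\big)+\sum_{i,j}\tau\big((x_jY_ip)(Y_jp^\perp\zeta_i)\big)+\sum_{i,j}\tau\big((\zeta_ix_j)(Y_ipY_jp)\big).$$
Apply Cauchy–Schwarz over the pairs $(i,j)$ with the indicated brackets, using
$$\sum_jx_j^2\le2,\qquad\sum_iY_i^2\le8,\qquad\sum_ip^\perp Y_i^2p^\perp\le2\sigma^2.$$
The three sums are bounded in absolute value by
$$\sqrt2\|\zeta\|_2\cdot\sqrt2\sigma\varepsilon,\qquad\sqrt2\varepsilon\cdot\sqrt2\sigma\|\zeta\|_2,\qquad\sqrt2\|\zeta\|_2\cdot\sqrt8\,\|pYp\|_2,$$
respectively. Thus $\|R\|_2\le12\eta$.

**Step 4: $Q\|h\|_2=O(\eta)$.** Put $w=x+x'$. The entries of the left side of (3.7) are self-adjoint. Subtracting from (3.7) its adjoint therefore gives
$$Q\|wh-hw\|_2=O(\eta).$$
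Since $\sum_iw_i^2\le8$, we also have
$$\|hwp_2\|_2\le\|hp^\perp\|\,\|wp\|_2+4\|pwp\|_2\le\sigma^2\sqrt{8\tau(p)}+8\eta=O(\eta).$$
Hence $Q\|whp_2\|_2=O(\eta)$.

On the other hand,
$$\sum_iw_i^2=2\sum_ix_i^2+2\sum_ix_i'^2-2h\ge4-4\eta-2h.$$
As $hp_2\le\frac32p_2$, this yields $p_2(\sum_iw_i^2)p_2\ge\frac12p_2$. Therefore $Q\|hp_2\|_2=O(\eta)$.

Moreover, $\|hp_1\|_2\le8\eta$ by (3.5), and $\|hp^\perp\|_2^2\le\sigma^2\tau(h)\le\eta^2$. Together these give $Q\|h\|_2=O(\eta)$.

By Steps 3 and 4, equation (3.7) now reads $(Q-\Phi_x)Y=O(\eta)$. By (3.6), $(Q-\Phi_x)x=O(\eta)$. Subtracting gives $(Q-\Phi_x)x'=O(\eta)$. ∎

## 4. Summable deformations

Let $\mathcal S_\kappa$ denote the Schatten class of exponent $\kappa\in[2,\infty)$.

**Definition 4.1.** A *$\kappa$-summable deformation* of a $\mathrm{II}_1$ factor $N$ consists of a $\mathrm{II}_1$ factor $\widetilde N\supset N$, a pointwise $\|\cdot\|_2$-continuous action $\alpha$ of $\mathbb R$ on $\widetilde N$, and an automorphism $\beta$ of $\widetilde N$. We require
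$$\beta|_N=\mathrm{id},\qquad\beta\alpha_t=\alpha_{-t}\beta,$$
and the following two conditions, where $E:\widetilde N\to N$ is the trace-preserving expectation.

* **(D1)** The space $L^2(\widetilde N)\ominus L^2(N)$ is the closed span of elements $\zeta\in\widetilde N$ for which $y\mapsto E(\zeta y\zeta^*)$ belongs to $\mathcal S_\kappa(L^2(N))$.
* **(D2)** The space $L^2(\widetilde N)$ is the closed span of elements $\zeta\in\widetilde N$ for which $y\mapsto E(\zeta\alpha_1(y)\zeta^*)$ belongs to $\mathcal S_\kappa(L^2(N))$.

The deformation is *compact* if $E\alpha_t$ is a compact operator on $L^2(N)$ for $0<t\le1$.

Both notions pass from $N$ to $N\otimes M_n(\mathbb C)$: tensor the automorphisms with the identity and the elements $\zeta$ with matrix units.

**Lemma 4.2.** *Let $N$ have a $\kappa$-summable deformation. Let $x$ be a tuple of self-adjoint elements of $N$ with $\|\sum_ix_i^2\|\le2$ and $\|\sum_ix_i\otimes x_i^{\rm op}\|_{\min}\le\delta$. Then the following operators have norm at most $2\delta^{2/\kappa}$:*

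1. *$\Phi_x$ on $L^2(\widetilde N)\ominus L^2(N)$;*
2. *$\zeta\mapsto\sum_ix_i\zeta\alpha_1(x_i)$ on $L^2(\widetilde N)$.*

*Proof.* Let $\pi$ be $\mathrm{id}$ or $\alpha_1$, and consider the self-adjoint operator $\Psi(\zeta)=\sum_ix_i\zeta\pi(x_i)$. Let $\zeta\in\widetilde N$ be such that $\phi(y)=E(\zeta\pi(y)\zeta^*)$ belongs to $\mathcal S_\kappa$.

For a word $w=i_1\dots i_n$ put $x_w=x_{i_1}\cdots x_{i_n}$. Let $G_n$ be the positive operator $\sum_{|w|=n}\langle x_w,\cdot\rangle x_w$ on $L^2(N)$. Then
$$\langle\zeta,\Psi^n\zeta\rangle=\sum_{|w|=n}\tau(x_w\phi(x_w^*))=\operatorname{Tr}(\phi G_n).$$
We have $\|G_n\|_{\mathcal S_1}=\sum_w\|x_w\|_2^2\le2^n$, and
$$\|G_n\|_{\mathcal S_2}^2=\sum_{v,w}|\tau(x_v^*x_w)|^2=\Big\|\Big(\sum_ix_i\otimes x_i^{\rm op}\Big)^n\Big\|_2^2\le\delta^{2n}.$$
Hölder's inequality gives
$$|\langle\zeta,\Psi^n\zeta\rangle|\le\|\phi\|_{\mathcal S_\kappa}\|G_n\|_{\mathcal S_1}^{1-2/\kappa}\|G_n\|_{\mathcal S_2}^{2/\kappa}\le\|\phi\|_{\mathcal S_\kappa}(2\delta^{2/\kappa})^n$$
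for all $n$. Thus $\zeta$ lies in the spectral subspace of $\Psi$ for $[-2\delta^{2/\kappa},2\delta^{2/\kappa}]$. This subspace is closed, so (D1) and (D2) finish the proof. ∎

**Lemma 4.3.** *Let $N$ be the centralizer of the vacuum state of $\Gamma_{q'}(K_{\mathbb R},V)$.*

1. *If $d'=\dim K_{\mathbb R}<\infty$, $\kappa\geq2$ and $2d'|q'|^\kappa<1$, then $N$ has a compact $\kappa$-summable deformation.*
2. *If $q'=0$ and $V$ is trivial, so that $N$ is a free group factor, then $N$ has a $2$-summable deformation.*

*Proof.* In case 2 put $\kappa=2$. Let $\widetilde N$ be the centralizer of the vacuum state of $\Gamma_{q'}(K_{\mathbb R}\oplus K_{\mathbb R},V\oplus V)$. It is a $\mathrm{II}_1$ factor by (F1), and it contains $N$ through the first summand.

Let $\alpha_t$ and $\beta$ be the second quantizations of the rotation by $\pi t/2$ and of $1\oplus(-1)$. They commute with the modular group, so they preserve $\widetilde N$. They satisfy the required relations. On $L^2(N)$, the operator $E\alpha_t$ multiplies tensors of length $n$ by $\cos(\pi t/2)^n$. This gives compactness in case 1.

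Let $\Pi_1$ and $\Pi_2$ be the projections of $\mathcal F_{q'}(K\oplus K)$ onto the Fock spaces of the two summands. Then $\Pi_1$ implements $E$.

The space $L^2(\widetilde N)$ is the closed span of the modular-invariant elementary tensors $\xi$ whose letters are eigenvectors of $V\oplus V$, each lying in one of the two summands. Those with at least one letter in the second summand span a dense subspace of $L^2(\widetilde N)\ominus L^2(N)$. For such a tensor $\xi$, put $\zeta=W(\xi)\in\widetilde N$. It suffices to show that:

* $\Pi_1\zeta J\zeta J\Pi_1\in\mathcal S_\kappa$ if $\xi$ has a letter in the second summand;
* $\Pi_1\zeta J\zeta J\Pi_2\in\mathcal S_\kappa$ always.

The operator $\Theta$ on $\mathcal F_{q'}(K\oplus K)$ belongs to $\mathcal S_\kappa$. In case 1 this is because $\sum_n(2d')^n|q'|^{n\kappa}<\infty$. In case 2 it has rank one.

By (2.3), $\zeta J\zeta J$ is a finite linear combination of operators $L^+L^-R^+R^-$. Here $L^+$ and $R^+$ are products of left and right creation operators, and $L^-$ and $R^-$ are products of left and right annihilation operators. Each letter of $\xi$ contributes a factor to $L^+$ or to $L^-$. By (2.1),
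$$L^+L^-R^+R^-\equiv L^+R^+R^-L^-\pmod{\mathcal S_\kappa}.$$

If $\xi$ has a letter in the second summand, then $\Pi_1L^+=0$ or $L^-\Pi_1=0$. This proves the first claim.

Annihilation operators preserve the range of $\Pi_2$, and $\Pi_1L^+R^+\Pi_2$ vanishes on $\Omega^\perp$. So $\Pi_1L^+R^+R^-L^-\Pi_2$ has rank at most one. This proves the second claim. ∎

## 5. The approximate relation in the centralizer

Fix $0<|q|\le q_0<1$. In this section, $O(\cdot)$ refers to operator norms, with constants depending only on $q_0$.

Let $U$ be almost periodic and $M=\Gamma_q(H_{\mathbb R},U)$. Then $H_{\mathbb R}$ is an orthogonal sum of planes on which $U$ acts by rotations, possibly trivial ones, and at most one line. The complexification of the $i$-th plane has an orthonormal basis $f_i,g_i\in H$ of eigenvectors such that $Sf_i=\lambda_i^{1/2}g_i$ with $0<\lambda_i\le1$. Thus
$$a_i=\ell(f_i)+\lambda_i^{1/2}\ell(g_i)^*\in M$$
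is an eigenoperator of the modular group. Define self-adjoint elements
$$z_i=\lambda_i^{-1/2}\big(a_i^*a_i-q\,a_ia_i^*-1+q\lambda_i\big)\in M_\varphi.$$
Expanding with (2.1) gives $z_i=B_i+B_i^*+D_i$, where
$$B_i=\ell(g_i)\ell(f_i)-q\,\ell(f_i)\ell(g_i),\qquad D_i=(1-q^2)\lambda_i^{1/2}\ell(g_i)\ell(g_i)^*.$$
In particular $\|z_i\|=O(1)$, however small $\lambda_i$ is. The vectors
$$z_i\Omega=B_i\Omega=g_i\otimes f_i-q\,f_i\otimes g_i$$
are mutually orthogonal and have squared norm $1-q^2$.

**Lemma 5.1.** *There is $C_0=C_0(q_0)$ with the following property. Let $1\le m\le\frac12\dim H_{\mathbb R}$, and put*
$$x_i=\frac{z_i}{\sqrt{m(1-q^2)}}\quad(1\le i\le m),\qquad\delta=\frac{C_0}{\sqrt m}.$$
*Then:*

* *(a) $x$ is a $(q^4,\delta)$-tuple;*
* *(b) $\|\sum_ix_i\otimes x_i^{\rm op}\|_{\min}\le\delta$;*
* *(c) $\|\Phi_x-\Theta^2\|\le\delta$ on $L^2(M_\varphi)$.*

*Proof.* Call a family $(T_i)_{i\le m}$ *row-bounded* if $\|\sum_iT_iT_i^*\|=O(1)$. This property is preserved by sums, by conjugation with $J$, and by multiplication on the right by uniformly bounded operators. By (2.2), the families $(\ell(f_i))$, $(\ell(g_i))$, $(B_i)$ and $(D_i)$ are row-bounded.

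Suppose $(T_i)$ is row-bounded and $\max_i\|X_i\|=O(1)$. Then
$$\sum_iT_iX_i,\qquad[T_jX_i]_{i,j},\qquad[X_iT_j]_{i,j}\qquad\text{are all }O(\sqrt m).\tag{5.1}$$
For the sum this is the row–column inequality. Each matrix has $m$ rows, each of norm $O(1)$. Taking adjoints,
$$\sum_iX_iT_i^*,\qquad[X_jT_i^*]_{i,j},\qquad[T_i^*X_j]_{i,j}\qquad\text{are all }O(\sqrt m).\tag{5.2}$$
From now on put $T_i=B_i+D_i$, so that $z_i=T_i+B_i^*=T_i^*+B_i$.

(a) We have
$$z_jz_i=T_jz_i+B_j^*T_i^*+B_j^*B_i,\qquad z_iz_j=z_iT_j+T_i^*B_j^*+B_iB_j^*.$$
By (5.1) and (5.2),
$$[z_jz_i-q^4z_iz_j]_{i,j}=[B_j^*B_i-q^4B_iB_j^*]_{i,j}+O(\sqrt m).$$
By (2.1), $B_j^*B_i=q^4B_iB_j^*$ for $i\ne j$. So the matrix on the right is diagonal, and has norm $O(1)$.

Similarly, $\sum_iz_i^2=\sum_iB_i^*B_i+O(\sqrt m)$. Moving the annihilation operators to the right gives
$$B_i^*B_i=(1-q^2)+X_i\ell(f_i)^*+X_i'\ell(g_i)^*$$
with $X_i,X_i'=O(1)$. The scalar is identified by evaluating at $\Omega$. By (5.2), $\sum_iz_i^2=m(1-q^2)+O(\sqrt m)$.

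(b) Write
$$z_i\otimes z_i^{\rm op}=(T_i\otimes1)(1\otimes z_i^{\rm op})+(1\otimes z_i^{\rm op})(B_i\otimes1)^*,$$
and apply (5.1) and (5.2).

(c) On $L^2(M_\varphi)$, the operator $\Phi_x$ is the restriction of $\sum_ix_iJx_iJ$. As in (a),
$$\sum_iz_iJz_iJ=\sum_iB_i^*JB_iJ+O(\sqrt m).$$
Now $JB_iJ$ is a linear combination of products of two right creation operators. Moving the two left annihilation operators to the right with (2.1) gives
$$B_i^*JB_iJ=\gamma_i\Theta^2+X_i\ell(f_i)^*+X_i'\ell(g_i)^*$$
with scalars $\gamma_i$ and new operators $X_i,X_i'=O(1)$. Since $z_i$ is a self-adjoint element of the centralizer, $Jz_i\Omega=z_i\Omega$. Hence $\gamma_i=\langle z_i\Omega,Jz_i\Omega\rangle=1-q^2$. Summing over $i$ and applying (5.2) proves (c). ∎

The next lemma will supply condition (3.2). It is the only source of the dependence on $\|A\|$.

**Lemma 5.2.** *For every $n\ge1$ there is $L=L(q_0,n)\geq1$ such that, if $\dim H_{\mathbb R}<\infty$ and $y\in M_\varphi$ satisfies $0\le y\le1$, then*
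$$\langle y\Omega,\Theta^2y\Omega\rangle\le L\|A\|^n\varphi(y)^2+q^{2n}\varphi(y).$$

*Proof.* We first check a crude form of the Haagerup-type inequality of Bożejko and Hiai (see [Hi]):
$$\|W(\xi)\|\le L^{1/2}\|A\|^{n/2}\|\xi\|\qquad\text{for }\xi\in\bigoplus_{j<n}H^{\otimes j}.\tag{5.3}$$

It suffices to treat $\xi\in H^{\otimes j}$ with $j<n$. Let $\|\xi\|_0$ be its ordinary Hilbert tensor norm. For a word $v$ in an orthonormal basis of $H$, write $\ell_v$ for the corresponding product of creation operators.

By (2.3), $W(\xi)$ is a sum of $2^j$ operators of the form $\sum_{v,w}b_{v,w}\ell_v\ell_w^*$. In each of them, $v$ and $w$ have fixed lengths with sum $j$, and the scalar matrix $(b_{v,w})$ has Hilbert–Schmidt norm at most $\|A\|^{j/2}\|\xi\|_0$. By (2.2), the row $(\ell_v)_{|v|=l}$ has norm at most $(1-q_0)^{-l/2}$. Therefore
$$\|W(\xi)\|\le2^j(1-q_0)^{-j/2}\|A\|^{j/2}\|\xi\|_0.$$

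The $q$-symmetrizer $\sum_{\pi\in S_j}q^{\mathrm{inv}(\pi)}\pi$ is positive and invertible in the group C\*-algebra of $S_j$ [BS], and it depends continuously on $q\in[-q_0,q_0]$. Hence $\|\xi\|_0\le C(q_0,j)\|\xi\|$. This proves (5.3).

Now let $\xi$ be the component of $y\Omega$ of length less than $n$. It is modular-invariant, so $W(\xi)\in M_\varphi$. Since $\varphi$ is a trace on $M_\varphi$,
$$\|\xi\|^2=\varphi(W(\xi)^*y)\le\|W(\xi)\|\,\varphi(y).$$
By (5.3), $\|\xi\|^2\le L\|A\|^n\varphi(y)^2$. The remaining component of $y\Omega$ contributes at most $q^{2n}\varphi(y^2)\le q^{2n}\varphi(y)$. ∎

## 6. Proofs of the main results

**Theorem 6.1.** *There is $c'=c'(q_0)$ with the following property. Let $0<|q|\le q_0$, let $d=\dim H_{\mathbb R}<\infty$, and let $M=\Gamma_q(H_{\mathbb R},U)$. If $M_\varphi$ is stably isomorphic to a $\mathrm{II}_1$ factor $N$ with a $\kappa$-summable deformation, then*
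$$d\le|q|^{-c'\kappa}\|A\|^{c'}.$$

*Proof.* After replacing $N$ by a matrix algebra over it, we may assume that $M_\varphi=eNe$ for a projection $e\in N$. Rescale the trace of $\widetilde N$ so that $\tau(e)=1$. This does not affect the operator norm bounds of Lemma 4.2.

**Choice of constants.** Put $Q=q^4$ and $\sigma=Q/(10C_1)$. Choose $n$, depending only on $q_0$, such that $q^{2n}\le\sigma^4/4$ whenever $0<|q|\le q_0$. With $L=L(q_0,n)$ from Lemma 5.2, define $\varepsilon>0$ by
$$\varepsilon^2=\frac{\sigma^6}{4L\|A\|^n}.$$
Let $m=\lfloor d/2\rfloor$. Take $x$ and $\delta$ from Lemma 5.1, and put $\rho=2\delta^{2/\kappa}$. We show that the inequalities
$$\delta\le\sigma\varepsilon,\qquad\rho\le\sigma^4/4\tag{6.1}$$
cannot both hold. Suppose that they do. Then also $\delta\le\rho\le Q/2$.

**Small projections.** The operator $\Phi_x$ commutes with $E$. By Lemmas 4.2 and 5.1(b), it has norm at most $\rho$ on the kernel of $E$.

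Let $p\in e\widetilde Ne$ be a projection with $\tau(p)\le\varepsilon^2/\sigma^2$, and put $y=E(p)\in M_\varphi$. Lemmas 5.1(c) and 5.2 give
$$
\begin{aligned}
\|pxp\|_2^2&=\langle y,\Phi_xy\rangle+\langle p-y,\Phi_x(p-y)\rangle\\
&\le\big(L\|A\|^n\tau(p)+q^{2n}+\delta+\rho\big)\tau(p)\\
&\le\sigma^4\tau(p)\le\sigma^2\varepsilon^2.
\end{aligned}
$$
Thus, in $e\widetilde Ne$, the tuple $x$ is a $(Q,\sigma\varepsilon)$-tuple satisfying (3.2). The same is true of its image under any automorphism of $e\widetilde Ne$.

**Doubling.** Call $t>0$ *good* if there is a unitary $u\in\widetilde N$ with
$$u\alpha_t(e)u^*=e,\qquad\|x-u\alpha_t(x)u^*\|_2<\varepsilon.$$
In a $\mathrm{II}_1$ factor, equivalent projections that are close in $2$-norm are conjugate by a unitary close to $1$ in $2$-norm [Co2, Lemma 1.4]. Hence every sufficiently small $t$ is good.

Let $t$ be good, with unitary $u$. Then $\operatorname{Ad}u\circ\alpha_t$ restricts to an automorphism of $e\widetilde Ne$. So Proposition 3.1 applies in $e\widetilde Ne$ to $x$ and $u\alpha_t(x)u^*$, and gives a unitary $u_0\in e\widetilde Ne$.

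Replace $u$ by $(u_0+1-e)u$ and put $x'=u\alpha_t(x)u^*$. We still have $u\alpha_t(e)u^*=e$, and now
$$\|(Q-\Phi_x)x'\|_2\le C_1\sigma\varepsilon=Q\varepsilon/10.$$
Apply $1-E$. Since $\rho\le Q/2$, we get $\|x'-E(x')\|_2\le\varepsilon/5$. As $\beta$ fixes $N$,
$$\|x'-\beta(x')\|_2\le2\varepsilon/5.$$

Put $v=\alpha_t(\beta(u)^*u)$. Then
$$v\alpha_{2t}(e)v^*=\alpha_t\beta(u^*eu)=\alpha_t\beta\alpha_t(e)=e.$$
Since $\beta(x')=\beta(u)\alpha_{-t}(x)\beta(u)^*$, we also have
$$\|x-v\alpha_{2t}(x)v^*\|_2=\|\beta(x')-x'\|_2<\varepsilon.$$
Therefore $2t$ is good. Starting from $t=2^{-j}$ with $j$ large, we conclude that $1$ is good.

**Contradiction.** Let $u$ witness that $1$ is good, and put $\zeta=eu$. Then $\|\zeta\|_2=1$, and
$$\Big\langle\zeta,\sum_ix_i\zeta\alpha_1(x_i)\Big\rangle=\|x\|_2^2-\tfrac12\|x-u\alpha_1(x)u^*\|_2^2\ge1-\delta-\tfrac12\varepsilon^2>\tfrac12.$$
By Lemma 4.2(2), the left side is at most $\rho<1/2$. This is a contradiction.

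So (6.1) fails. Since $\delta^2=C_0^2/m$, it follows that
$$d\le3m\le3C_0^2\max\big\{4L\|A\|^n\sigma^{-8},\ (8\sigma^{-4})^\kappa\big\}.$$
Here $\sigma=q^4/(10C_1)$. Every constant depending only on $q_0$ is bounded by a fixed power of $1/q_0\le1/|q|$. This gives the stated bound. ∎

**Theorem 6.2.** *Let $q\ne0$, let $U$ be almost periodic with $\dim H_{\mathbb R}=\infty$, and let $M=\Gamma_q(H_{\mathbb R},U)$. Let $N$ have a compact $\kappa$-summable deformation. Then $M_\varphi$ is not isomorphic to a subfactor of a corner $eNe$.*

*Proof.* Suppose that $M_\varphi\subset eNe$, and normalize $\tau(e)=1$. Put $Q=q^4$. Take $x$ and $\delta$ from Lemma 5.1, with $m$ so large that $\delta+2\delta^{2/\kappa}\le Q/2$.

The elements $y_l=z_l/\sqrt{1-q^2}$, $l\ge1$, are orthonormal and uniformly bounded in operator norm. Each $y_l\Omega$ has length $2$. So Lemma 5.1(c) gives
$$\|(Q-\Phi_x)y_l\|_2\le\delta\qquad\text{for all }l.\tag{6.2}$$
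For $\zeta\in\widetilde N$,
$$\|\Phi_{\alpha_t(x)}(\zeta)-\Phi_x(\zeta)\|_2\le2\|\zeta\|\sum_{i\le m}\|x_i\|\,\|\alpha_t(x_i)-x_i\|_2.$$
Applying $\alpha_t$ to (6.2), we can therefore fix $t\in(0,1]$ such that
$$\|(Q-\Phi_x)\alpha_t(y_l)\|_2\le\delta+Q/4\qquad\text{for all }l.$$
Apply $1-E$ and Lemma 4.2(1) to obtain
$$Q\|(1-E)\alpha_t(y_l)\|_2\le2\delta^{2/\kappa}+\delta+Q/4\le3Q/4.$$
But $y_l\to0$ weakly and $E\alpha_t$ is compact. So the left side tends to $Q$, a contradiction. ∎

**Lemma 6.3.** *Let $U$ be almost periodic. Suppose that $M=\Gamma_q(H_{\mathbb R},U)$ is stably isomorphic to $M_1=\Gamma_{q'}(K_{\mathbb R},V)$.*

1. *If $q'=0$, then $M_\varphi$ is stably isomorphic to a free group factor.*
2. *If $\dim K_{\mathbb R}<\infty$, then $M_\varphi$ is stably isomorphic to the centralizer of the vacuum state of $M_1$.*

*Proof.* By (F1), either both representations are trivial or both factors are of type III. In the first case the centralizers are the factors themselves. In the second case $M\cong M_1$, and we apply (F1) together with (F3) or (F2), respectively. ∎

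**Proof of Theorem A.** Put $c=2c'$. Part 1 follows from Lemmas 6.3(1) and 4.3(2) and from Theorem 6.1 with $\kappa=2$.

For part 2, put
$$\kappa=2+\frac{\log(2d')}{\log(1/|q'|)}.$$
Then $2d'|q'|^\kappa=|q'|^2<1$. Lemmas 6.3(2) and 4.3(1) and Theorem 6.1 give
$$d\le|q|^{-2c'}\|A\|^{c'}(2d')^{\,c'\log|q|/\log|q'|}.$$
The claim follows because $\|A\|\geq1$ and $2d'\le(d')^2$. ∎

**Proof of Corollary B.**

(1) Interpolated free group factors are stably isomorphic to free group factors, so Theorem A(1) applies. The C\*-algebra of $d\ge2$ free semicirculars has a unique tracial state [Avi]. An isomorphism of the two C\*-algebras would therefore preserve the vacuum traces, and would extend to the von Neumann algebras.

(2) Passing to multiples of $U$ changes neither $\|A\|$ nor the group generated by the eigenvalues of $A$. So the type and the $\mathrm{Sd}$-invariant are constant, by [KSW] and (F2). Now apply both parts of Theorem A, with $q'=q$ in the second.

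(3) Let $c=c(1/2)$. Given $k$, choose $1/2\ge q_1>\dots>q_k>0$ such that $c\log q_i/\log q_j\le1/2$ whenever $i<j$. An isomorphism $\Gamma_{q_i}(\mathbb R^d)\cong\Gamma_{q_j}(\mathbb R^d)$ with $i<j$ would give $d\le q_i^{-c}d^{1/2}$. So these $k$ factors are pairwise non-isomorphic once $d>q_k^{-2c}$. ∎

**Proof of Theorem C.** If $U$ is not almost periodic, the statement follows from (F4).

Let $U$ be almost periodic, and suppose that one of the excluded isomorphisms exists. Every free group factor embeds in $L(\mathbb F_2)=\Gamma_0(\mathbb R^2)$. So in either case, Lemma 6.3 embeds $M_\varphi$ in a corner of $N\otimes M_n(\mathbb C)$, where $N$ is the vacuum centralizer of a $q'$-Araki–Woods factor of a finite-dimensional representation.

By Lemma 4.3(1), $N\otimes M_n(\mathbb C)$ has a compact $\kappa$-summable deformation for some $\kappa<\infty$. This contradicts Theorem 6.2. ∎
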